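\documentclass{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{assumption}[theorem]{Assumption}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\rd}{\,\mathrm d}
\newcommand{\e}{\mathrm e}
\newcommand{\I}{\mathrm i}
\newcommand{\cN}{\mathcal N}
\newcommand{\fS}{\mathfrak S}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Ran}{Ran}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\ind}{ind}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\capa}{cap}

\begin{document}

\title[The CLR inequality at positive energies]{The Cwikel--Lieb--Rozenblum inequality\\ at positive energies}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We extend the Cwikel--Lieb--Rozenblum inequality to the continuous spectrum: at every positive energy, the spectral shift function of an attractive potential is bounded by a multiple of the classical phase space volume. For repulsive potentials it is bounded by twice the Born term, and also by a capacity. The proofs rest on an endpoint form of Cuenin's Schatten bound for the free resolvent.
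\end{abstract}

\maketitle

\section{Introduction}

The size of the spectral shift function of a Schr\"odinger operator has been estimated in many ways, see for instance \cite{So,PuInt,PuPoly,HKNSV,CHK}. For $H_0=-\Delta$ and $H=H_0+V$, this function is determined by Krein's formula
\[
\Tr(f(H)-f(H_0))=\int f'(\lambda)\xi(\lambda;V)\rd\lambda .
\]
If $\lambda<0$, then $-\xi$ is the number of eigenvalues below $\lambda$. If $\lambda>0$, then $\xi$ is the scattering phase, $\det S(\lambda)=\e^{-2\pi\I\xi}$, and $-\xi$ measures the number of particles that $V$ draws from a Fermi sea filled up to $\lambda$. Let $\rho(\lambda)=(2\pi)^{-d}|\{\eta\in\R^d:|\eta|^2<\lambda\}|$. For $d\geq3$, $V\leq0$ and $\lambda<0$, the inequality of Cwikel, Lieb and Rozenblum \cite{Cw,Li,Ro} reads
\begin{equation}\label{CLR}
|\xi(\lambda;V)|\leq C_d\int_{\R^d}\big|\rho(\lambda-V(x))-\rho(\lambda)\big|\rd x .
\end{equation}
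Both sides make sense for $\lambda>0$, and the question is whether the inequality persists there.

Semiclassical bounds are known after integration over the energy. They are due to Pushnitski \cite{PuInt} and, with the first order term subtracted, to Frank, Lewin, Lieb and Seiringer \cite{FLLS}. Since $\xi$ is not monotone in $\lambda$, they do not control it at a given energy. Indeed, uniform pointwise bounds fail for the Laplacian in large boxes \cite{Ki} and for the Landau Hamiltonian, see the discussion in \cite{CHK}. For the Laplacian on $\R^d$, Sobolev \cite{So} proved pointwise bounds for potentials with power decay. Pushnitski \cite{PuPoly}, who treated all powers of $-\Delta$, came within logarithms of \eqref{CLR}: in his estimates the integral of $|V|$ carries a logarithm of the energy and a logarithmic weight in $x$. As far as we know, these are the best bounds available, and \eqref{CLR} has remained open.

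Here we prove \eqref{CLR} for all $V\leq 0$ and every $\lambda>0$, together with its analogues for all powers of the Laplacian. For $V\geq0$ we show that \eqref{CLR} is false, that
\begin{equation}\label{Born}
\xi(\lambda;V)\leq2\rho'(\lambda)\int_{\R^d}V\rd x
\end{equation}
holds instead, and that the correct substitute for the phase space volume is a capacity.

Our starting point is the work of Cuenin \cite{Cu} on complex eigenvalues, which builds on Frank and Sabin \cite{FS}. Cuenin factorizes the symbol near the energy surface, deduces uniform Schatten bounds for the sandwiched resolvent, and inserts them into a Jensen-type inequality for a determinant. For integrable potentials his estimate \cite[Lemma 4.4]{Cu} is
\begin{equation}\label{Cuenin}
\big\||V|^{1/2}\chi^2(D)(H_0-z)^{-1}|V|^{1/2}\big\|_{\fS^{1+\epsilon}}\leq C_\epsilon\|V\|_1,
\end{equation}
where $\chi$ is a bump function. This leads to a bound for $\xi$ of order $\|V\|_1^{1+\epsilon}$, whereas \eqref{CLR} requires the power one. We reach the endpoint by observing that each factor of the symbol propagates in one direction only. After multiplication by $|V|^{1/2}$ on both sides it becomes a dissipative Volterra operator, and the argument of the determinant of such an operator is controlled by its trace. This last fact belongs to the theory of Liv\v sic, Krein and Matsaev \cite{GK}; we prove the version we need.

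The paper is organized as follows. Section 2 contains the assumptions, the main theorems and the proof of \eqref{Born}, up to one lemma. The resolvent estimates are established in Section 3 and the main theorems in Section 4. In Section 5 we bound the scattering phase shifts and prove Weyl's law for $\xi$ without any regularity or pointwise decay of $V$. Two auxiliary lemmas are proved in the appendices.

Notation: We write $x=(x_1,x')$, $\eta=(\eta_1,\eta')$, $D=-\I\nabla$ and $V_\pm=\max(\pm V,0)$. The Schatten classes are $\fS^p$, and $R_0(z)=(H_0-z)^{-1}$. For compact selfadjoint $M$ and $r>0$, $n_\pm(r;M)$ is the number of eigenvalues of $\pm M$ larger than $r$. For compact $K$ we put
\[
K[t]=\re K+t\im K,\qquad
\cN_\pm(r;K)=\int_\R n_\pm(r;K[t])\rd\mu(t),\qquad \mathrm d\mu=\frac{\mathrm dt}{\pi(1+t^2)}.
\]
Weyl's eigenvalue inequalities and the bound $\mu((T,\infty))\leq1/(\pi T)$ give
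\begin{align}
\cN_\pm(r_1+r_2;K_1+K_2)&\leq\cN_\pm(r_1;K_1)+\cN_\pm(r_2;K_2),\label{sub}\\
\cN_\pm(r;K)&\leq n_\pm(r/2;\re K)+r^{-1}\|\im K\|_{\fS^1}.\label{crude}
\end{align}

\section{Main results}

\begin{assumption}\label{A1}
Let $d\geq2$, $s>0$ and $H_0=(-\Delta)^{s/2}$ on $L^2(\R^d)$. We set $\rho(\lambda)=(2\pi)^{-d}|\{|\eta|^s<\lambda\}|$ and, for $\lambda>0$ and $v\geq0$,
\[
\Phi_\lambda(v)=\begin{cases}\rho(\lambda+v)-\rho(\lambda)&\text{if }s<d,\\ v\log(2+v/\lambda)&\text{if }s=d,\\ \rho'(\lambda)v&\text{if }s>d.\end{cases}
\]
\end{assumption}

\begin{assumption}\label{A2}
The potential $V$ is real and belongs to $L^1\cap L^q$, where $q=d/s$ if $s<d$, $q>1$ if $s=d$, and $q=1$ if $s>d$.
\end{assumption}

For $s<d$ and $V\leq0$, Assumption \ref{A2} says exactly that the phase space volume $\int\Phi_\lambda(V_-)$ is finite. In all cases $|V|^{1/2}(H_0+1)^{-1/2}$ is compact, and $H=H_0+V$ is defined as a form sum.

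We use the standard representative of $\xi$ that is defined at every energy. Write $V=G_V^*JG_V$, where $G_Vu=(V_+^{1/2}u,V_-^{1/2}u)$ and $J=1\oplus(-1)$ on $L^2\oplus L^2$. The norm limit
\[
K_V(\lambda)=G_VR_0(\lambda+\I0)G_V^*,\qquad\lambda>0,
\]
exists, is compact, and depends continuously on the outer factors in $L^2\cap L^{2q}$. To see this, let $\chi\in C_c^\infty(\R^d\setminus\{0\})$ equal one near $\{|\eta|^s=\lambda\}$. The kernel of $\chi^2(D)R_0(\lambda+\I\epsilon)$ is bounded uniformly in $\epsilon$ by \cite[Lemma 3.3]{Cu}, and it converges pointwise. Its contribution therefore converges in $\fS^2$. For the rest, note that $(H_0+1)(1-\chi^2(D))R_0(\lambda+\I\epsilon)$ converges in norm.

For compact selfadjoint $M$, let $P$ and $Q$ be the spectral projections of $J+M$ and $J$ for $(-\infty,0)$, and set
\begin{equation}\label{iota}
\iota(M)=\dim(\Ran P\cap\ker Q)-\dim(\ker P\cap\Ran Q).
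\end{equation}
This integer is nonincreasing in $M$ (Lemma \ref{index}). We put
\begin{equation}\label{xi}
\xi(\lambda;V)=\int_\R\iota\big(K_V(\lambda)[t]\big)\rd\mu(t).
\end{equation}
This formula is due to Pushnitski \cite{PuRep,PuInv} and Gesztesy and Makarov \cite{GM}. By \cite{PuInv}, it agrees with Krein's function for almost every $\lambda>0$ whenever $(H+E)^{-n}-(H_0+E)^{-n}\in\fS^1$ for some $n>0$ and large $E$. The other hypotheses of \cite{PuInv} are that $G_V(H_0+1)^{-1/2}$ is compact and $G_V\mathbf 1_{[0,b]}(H_0)\in\fS^2$ for finite $b$. Both hold here.

\begin{theorem}\label{main}
Under Assumptions \ref{A1}--\ref{A2}, the integral \eqref{xi} converges absolutely for every $\lambda>0$, and
\[
-C\int_{\R^d}\Phi_\lambda(V_-)\rd x\leq\xi(\lambda;V)\leq C_1\rho'(\lambda)\int_{\R^d}V_+\rd x .
\]
The constants depend only on $d$ and $s$. If $s\leq2$, one can take $C_1=2$.
\end{theorem}

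For strong repulsive potentials there is a better bound, in terms of
\[
\capa_\lambda(V_+)=\inf_{\phi\in C_c^\infty(\R^d;\R)}\int_{\R^d}\big(|\nabla\phi|^2+\lambda\phi^2+V_+(1-\phi)^2\big)\rd x .
\]

\begin{theorem}\label{cap}
Let $s=2$ and let Assumptions \ref{A1}--\ref{A2} hold. Then, for every $\lambda>0$,
\begin{equation}\label{capup}
\xi(\lambda;V)\leq C_d\lambda^{d/2-1}\capa_\lambda(V_+).
\end{equation}
Conversely, if $V\geq0$ is bounded and compactly supported, then
\begin{equation}\label{caplow}
\lambda^{d/2-1}\capa_\lambda(V)\leq C_d\int_0^\infty\frac{\xi(\lambda\tau;V)}{(1+\tau)^{d+1}}\rd\tau .
\end{equation}
\end{theorem}

\begin{remark}
By \eqref{capup}, $\xi(\lambda;V)$ is at most $C\rho(\lambda)$ times the volume of the $\lambda^{-1/2}$-neighborhood of $\supp V_+$, however large $V_+$ is. Passing to a neighborhood is necessary, so that \eqref{CLR} fails for $V\geq0$. Indeed, let $V_n=n\mathbf 1\{|x_1|<1/n,\,|x'|<1\}$. Since $\int V_n\phi^2\leq C\|\phi\|_{H^1}^2$, we have $\capa_1(V_n)\geq c>0$. The right side of \eqref{CLR} is at most $C\rho(\lambda)/n$, which is incompatible with \eqref{caplow}.
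\end{remark}

The mechanism is easiest to see for \eqref{Born}, so we treat this case first.

\begin{proof}[Proof of Theorem \ref{main} for $s=2$ and $V\geq0$]
By scaling we may take $\lambda=1$. With $G=V^{1/2}$ and $K=GR_0(1+\I0)G$, formula \eqref{xi} becomes $\xi(1;V)=\cN_-(1;K)$. After a Fourier transform in $x'$, the operator $R_0(1+\I\epsilon)$ has the kernel $\I\e^{\I\kappa|x_1-y_1|}/(2\kappa)$, where $\kappa^2=1+\I\epsilon-|\eta'|^2$ and $\im\kappa>0$. This is dominated by the locally integrable function $|1-|\eta'|^2|^{-1/2}$. Hence, as distributions and with $k=(1-|\eta'|^2)^{1/2}$,
\begin{equation}\label{split}
\frac1{|\eta|^2-1-\I0}=\frac{\mathbf 1_{|\eta'|<1}}{2k}\left(\frac1{\eta_1-k-\I0}+\frac1{-\eta_1-k-\I0}\right)+\frac{\mathbf 1_{|\eta'|>1}}{|\eta|^2-1}.
\end{equation}
Accordingly $K=K_1+K_2+K_3$, first for $G\in C_c^\infty$ and then by continuity. We have $K_3\geq0$. Since $(2\pi)^{-d}\int_{|\eta'|<1}k^{-1}\rd\eta'=\rho'(1)$, Lemma \ref{oneway} below gives $\cN_-(1/2;K_j)\leq\rho'(1)\int V$ for $j=1,2$. By \eqref{sub},
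\[
\xi(1;V)\leq\cN_-(1;K_1+K_2)\leq2\rho'(1)\int V\rd x.\qedhere
\]
\end{proof}

\section{Uniform resolvent estimates at the trace class endpoint}

\begin{theorem}\label{resolvent}
Let $H_0$ and $q$ be as in Assumptions \ref{A1}--\ref{A2}, let $G\in L^2\cap L^{2q}$ be real, and let $K=GR_0(\lambda+\I0)G$. Then, for all $\lambda,r>0$,
\[
\cN_-(r;K)\leq\frac{C_1\rho'(\lambda)}r\int G^2\rd x,\qquad
\cN_+(r;K)\leq C\int\Phi_\lambda(G^2/r)\rd x .
\]
The constants depend only on $d$ and $s$, and $C_1=2$ if $s\leq2$.
\end{theorem}

\begin{lemma}\label{volterra}
Let $K$ be a compact operator with spectrum $\{0\}$, and assume that $\im K$ is nonnegative and trace class. Then $\cN_\pm(r;K)\leq(\pi r)^{-1}\Tr\im K$.
\end{lemma}

\begin{proof}
We may take $r=1$. Since $(-K^*)[t]=-K[-t]$, it is enough to treat $\cN_-$.

1. Let $A$ and $B>0$ be Hermitian $n\times n$ matrices, and consider the determinant
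\[
\Delta(t)=\det(1+A+tB)=\det B\prod_{l=1}^n(t-t_l).
\]
Its zeros $t_l$ are the eigenvalues of $-B^{-1/2}(1+A)B^{-1/2}$, so they are real. By Sylvester's law of inertia, $n_-(1;A+tB)=\#\{l:t_l>t\}$ for real $t$. Integrating, we get
\[
\pi\cN_-(1;A+\I B)=\sum_l\Big(\frac\pi2+\arctan t_l\Big)=\sum_l\arg(\I-t_l),
\]
where arguments are taken in $(0,\pi)$. For $\tau>0$ the eigenvalues of $1+A+\I\tau B$ lie in the open upper half-plane. The sum of their arguments and $\sum_l\arg(\I\tau-t_l)$ are two continuous arguments of $\Delta(\I\tau)$. Both tend to $n\pi/2$ as $\tau\to\infty$, so they coincide. If the eigenvalues $z_j$ of $A+\I B$ satisfy $|z_j|\leq\delta<1$, it follows that
\begin{equation}\label{matrix}
\pi\cN_-(1;A+\I B)=\sum_j\arg(1+z_j)\leq\sum_j\frac{\im z_j}{1-\delta}=\frac{\Tr B}{1-\delta}.
\end{equation}

2. Choose orthogonal projections $\Pi_n\uparrow1$ of rank $n$, and put $K_n=\Pi_nK\Pi_n+\I n^{-2}\Pi_n$. Then $K_n\to K$ in norm and $\Tr\im K_n\to\Tr\im K$. By upper semicontinuity of the spectrum, the spectral radius of $K_n$ tends to zero. Moreover, $n_-(1;K[t])\leq\liminf_n n_-(1;K_n[t])$ for each $t$. The claim follows from Fatou's lemma and \eqref{matrix}, applied on $\Ran\Pi_n$.
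\end{proof}

\begin{lemma}\label{oneway}
Let $0\leq a\in L^1(\R^{d-1})$, let $h:\R^{d-1}\to\R$ be measurable, and let $G\in L^2(\R^d)$ be real. For $\epsilon\geq0$ set $K=Ga(D')(D_1-h(D')-\I\epsilon)^{-1}G$, where $\epsilon=0$ stands for the limit from above. Then
\[
\cN_\pm(r;K)\leq r^{-1}(2\pi)^{-d}\|a\|_1\|G\|_2^2 .
\]
The same holds after any orthogonal change of coordinates.
\end{lemma}

\begin{proof}
The kernel of $K$ is $\I\mathbf 1_{x_1>y_1}G(x)g(x-y)G(y)$, where
\[
g(x)=(2\pi)^{1-d}\e^{-\epsilon|x_1|}\int\e^{\I x'\cdot\eta'+\I x_1h(\eta')}a(\eta')\rd\eta'.
\]
The function $g$ is the Fourier transform of a finite positive measure. In particular $|g|\leq g(0)$, so $K\in\fS^2$. In the kernel of $K^n$, the first coordinates of the $n-1$ integration variables are ordered. Hence
\[
\|K^n\|_{\fS^2}\leq\frac{(g(0)\|G\|_2^2)^n}{(n-1)!},
\]
and the spectrum of $K$ is $\{0\}$. The kernel of $\im K$ is $\frac12G(x)g(x-y)G(y)$. Thus $\im K\geq0$ and $\Tr\im K=\frac12g(0)\|G\|_2^2=\pi(2\pi)^{-d}\|a\|_1\|G\|_2^2$. Now apply Lemma \ref{volterra}.
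\end{proof}

The next lemma is the endpoint form of \eqref{Cuenin}. It uses the factorization from \cite{Cu}, but needs no curvature.

\begin{lemma}\label{endpoint}
Let $T\in C^\infty(\R^d)$ and $\chi\in C_c^\infty(\R^d)$ be real, and assume that $\nabla T\neq0$ on $\{T=\lambda\}\cap\supp\chi$. Then $L=\chi(D)(T(D)-\lambda-\I0)^{-1}$ has a bounded kernel, and for all real $G\in L^2$,
\[
\cN_\pm(r;GLG)\leq C(T,\chi,\lambda)\,r^{-1}\|G\|_2^2 .
\]
\end{lemma}

\begin{proof}
If $w\in L^1$, then $\|Gw(D)G\|_{\fS^1}\leq\|w\|_1\|G\|_2^2$. By \eqref{crude}, integrable multipliers therefore satisfy the estimate. Using \eqref{sub}, a partition of unity and a rotation, we may assume that
\[
T(\eta)-\lambda=e(\eta)\tau,\qquad\tau=\eta_1-h(\eta'),
\]
near $\supp\chi$, with smooth $h$ and smooth $e>0$. Put $\psi=\chi/e$ and $a(\eta')=\psi(h(\eta'),\eta')$. The symbol of $L$ is
\[
\frac{\psi}{\tau-\I0}=\frac a{\tau-\I0}-\frac a{\tau-\I}+w,\qquad w=\frac{\psi-a}\tau+\frac a{\tau-\I}.
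\]
The function $w$ is $O((1+\tau^2)^{-1})$ and compactly supported in $\eta'$, hence integrable. In the other two terms we write $a=a_+-a_-$ and use Lemma \ref{oneway}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{resolvent}]
By scaling and homogeneity we may take $\lambda=r=1$. In the difference
\[
b(\eta)=\frac1{|\eta|^s-1-\I0}-\frac2s\,\frac1{|\eta|^2-1-\I0}
\]
the singularities cancel, so $b$ is a continuous real function. Comparing $u\mapsto u^{s/2}$ with its tangent at $u=1$, we see that $b\geq0$ if $s\leq2$ and $b\leq0$ if $s\geq2$. By \eqref{split},
\[
K=K_1+K_2+Gm(D)G,\qquad m=\mathbf 1_{|\eta'|<1}\,b+\frac{\mathbf 1_{|\eta'|>1}}{|\eta|^s-1}.
\]
Here $K_1$ and $K_2$ are as in Lemma \ref{oneway} with $a=(sk)^{-1}\mathbf 1_{|\eta'|<1}$, so that
\[
\cN_\pm(r;K_j)\leq\frac{\rho'(1)}{2r}\|G\|_2^2,\qquad r>0,\quad j=1,2.
\]
If $s\leq2$, then $m\geq0$, and \eqref{sub} gives the bound for $\cN_-$ with $C_1=2$. If $s>2$, then $m_-\leq C(1+|\eta|^2)^{-1}\mathbf 1_{|\eta'|<1}$ is integrable, and the bound holds with a larger constant.

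The function $m_+$ is locally integrable, because the last term of \eqref{split} has $\eta_1$-integral $\pi(|\eta'|^2-1)^{-1/2}$. Also, $m_+\leq C|\eta|^{-s}$ for $|\eta|\geq2$. Therefore
\[
\int(vm_+-1)_+\rd\eta\leq Cv+Cv\int_{2\leq|\eta|\leq(Cv)^{1/s}}|\eta|^{-s}\rd\eta\leq C\Phi_1(v).
\]
Lemma \ref{rumin} now yields $n_+(1/3;Gm(D)G)\leq C\int\Phi_1(G^2)$. The bound for $\cN_+$ follows from \eqref{sub}, since $v\leq C\Phi_1(v)$.
\end{proof}

\section{Proof of Theorems \ref{main} and \ref{cap}}

\begin{proof}[Proof of Theorem \ref{main}]
The diagonal blocks of $K_V(\lambda)$ are $K^\pm=V_\pm^{1/2}R_0(\lambda+\I0)V_\pm^{1/2}$. Take $M=K_V(\lambda)[t]$ in \eqref{iota}. The space $\Ran P\cap\ker Q$ lies in $L^2\oplus0$, and the form of $1+K^+[t]$ is negative definite on it. The space $\ker P\cap\Ran Q$ lies in $0\oplus L^2$, and the form of $-1+K^-[t]$ is nonnegative on it. By the variational principle,
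\begin{equation}\label{pointwise}
-n_+(1/2;K^-[t])\leq\iota(K_V(\lambda)[t])\leq n_-(1;K^+[t]).
\end{equation}
We integrate against $\mu$ and apply Theorem \ref{resolvent}, noting that $\Phi_\lambda(2v)\leq C\Phi_\lambda(v)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{cap}]
By scaling, let $\lambda=1$. Put $G=V_+^{1/2}$.

1. Choose $\chi\in C_c^\infty(\R^d;[0,1])$ equal to one for $|\eta|\leq2$. Then
\[
\frac1{|\eta|^2-1-\I0}=\frac1{|\eta|^2+1}+\frac{2\chi}{|\eta|^2+1}\,\frac1{|\eta|^2-1-\I0}+\frac{2(1-\chi)}{|\eta|^4-1}.
\]
The last term is nonnegative. Let $L$ be the operator given by the middle term. By Lemma \ref{endpoint}, its kernel is bounded together with all derivatives.

Fix $t$, and let $\mathcal F$ be a subspace on which $1+K^+[t]$ is negative definite. For $0\neq f\in\mathcal F$ put $\nu=Gf\in L^1\cap H^{-1}$ and $w=(1-\Delta)^{-1}\nu$. Then
\begin{equation}\label{negative}
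\|f\|_2^2+\|w\|_{H^1}^2+\langle\nu,L[t]\nu\rangle<0 .
\end{equation}
Let $\phi\in C_c^\infty$ be real and set $U=|\nabla\phi|^2+\phi^2+G^2(1-\phi)^2$. From $\nu=(1-\phi)Gf+\phi(w-\Delta w)$ we obtain $\nu=\sum_{j=0}^dD_j\nu_j$, where $D_0=1$ and
\[
\nu_0=(1-\phi)Gf+\phi w+\nabla\phi\cdot\nabla w,\qquad\nu_j=-\I\phi\,\partial_jw\quad(1\leq j\leq d).
\]
Define $\mathbf f=(U^{-1/2}\nu_j)_{j=0}^d$, with the value zero where $U=0$. By Cauchy--Schwarz, $\|\mathbf f\|_2^2\leq2(\|f\|_2^2+\|w\|_{H^1}^2)$. Hence \eqref{negative} implies
\[
\tfrac12\|\mathbf f\|_2^2+\langle\mathbf f,\mathbf L[t]\mathbf f\rangle<0,\qquad\mathbf L=(L_{jl})_{j,l=0}^d,\quad L_{jl}=U^{1/2}D_jD_lLU^{1/2}.
\]
In particular, the linear map $f\mapsto\mathbf f$ is injective on $\mathcal F$. So $n_-(1;K^+[t])\leq n_-(1/2;\mathbf L[t])$, and \eqref{pointwise} gives $\xi(1;V)\leq\cN_-(1/2;\mathbf L)$.

Write $\mathbf L=\sum_{j\leq l}E_{jl}\otimes L_{jl}$ with real symmetric matrices $E_{jl}$. Up to a zero summand, each term is unitarily equivalent to $L_{jj}$ or to $L_{jl}\oplus(-L_{jl})$. By \eqref{sub} and Lemma \ref{endpoint}, $\cN_-(1/2;\mathbf L)\leq C_d\int U$. Taking the infimum over $\phi$ proves \eqref{capup}.

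2. Let $V\geq0$ be bounded with compact support, and put $X_0=(H_0+1)^{-1}$, $X=(H+1)^{-1}$. The operators $X_0^d-X^d$ and $GX_0^d$ are trace class \cite{Ya}. The kernels satisfy $0\leq X\leq X_0$ pointwise. Hence the trace class operator
\[
X_0^d-X^d-XVX_0^d=X(X_0^{d-1}-X^{d-1})
\]
preserves positivity, and so its trace is nonnegative. Write $XV=X_0G(1-GXG)G$ and $e_\eta=\e^{\I\eta\cdot x}$. Krein's formula gives
\[
d\int_0^\infty\frac{\xi(\tau;V)}{(1+\tau)^{d+1}}\rd\tau\geq\Tr XVX_0^d
=\int\frac{\langle Ge_\eta,(1-GXG)Ge_\eta\rangle}{(1+|\eta|^2)^{d+1}}\frac{\mathrm d\eta}{(2\pi)^d}.
\]
The numerator equals $\min_{w\in H^1}\big(\|w\|_{H^1}^2+\int V|e_\eta-w|^2\big)$. It is at least $\capa_1(V)$, as one sees by approximating $\phi=|w|$ in $H^1$. This proves \eqref{caplow}.
\end{proof}

\section{Further results}

Throughout this section, $H_0=-\Delta$.

\subsection{Bounds on phase shifts}
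The Birman--Krein formula involves a signed sum of phase shifts. Our argument also bounds their absolute values, with no smallness assumption and no averaging in energy.

\begin{theorem}
Let $d\geq2$, let $V$ be real, bounded and compactly supported, and let $\lambda>0$. Write the eigenvalues of $S(\lambda)$ as $\e^{2\I\delta_j}$ with $\delta_j\in(-\pi/2,\pi/2]$. Then
\[
\frac1\pi\sum_j|\delta_j|\leq2\rho'(\lambda)\int V_+\rd x+C_d\int\Phi_\lambda(V_-)\rd x .
\]
\end{theorem}

\begin{proof}
We use the relation between $\iota$ and the spectrum of $S$ found in \cite{PuInv}. Let $K=K_V(\lambda)$. By stationary scattering theory \cite{Ya}, $J+K$ is invertible and $S(\lambda)=1-2\I Z(J+K)^{-1}Z^*$, where $Z^*Z=\im K$.

Suppose $S(\lambda)u=\e^{2\I\delta}u$ with $\delta\neq0$, and put $f=(J+K)^{-1}Z^*u$. Then $Zf=-\e^{\I\delta}(\sin\delta)u$, which gives $(J+K[\cot\delta])f=0$. Thus the dimension of $\ker(J+K[\cot\delta])$ is at least the multiplicity of $\delta$. The form of $\im K$ is positive definite on this kernel, because $J+K$ is injective. By first order perturbation theory, the nonincreasing function $t\mapsto\iota(K[t])$ drops by that dimension at $t=\cot\delta$. Consequently,
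\[
\#\{j:|\cot\delta_j|<t\}\leq\iota(K[-t])-\iota(K[t]),\qquad t>0.
\]
Integration against $\mu$ yields $\pi^{-1}\sum_j|\delta_j|\leq\int|\iota(K[t])|\rd\mu(t)$. Now use \eqref{pointwise} and Theorem \ref{resolvent}.
\end{proof}

\subsection{Weyl asymptotics}
Let $V_\hbar=V(\hbar\,\cdot)$, so that $\xi(\lambda;V_\hbar)$ is the spectral shift function of the pair $-\hbar^2\Delta+V$, $-\hbar^2\Delta$. Put
\[
W(\lambda;V)=\int\big(\rho(\lambda)-\rho(\lambda-V)\big)\rd x .
\]
We use the following theorem of Robert \cite{Rob}. If $U\in C_c^\infty$ and the compact interval $I\subset(0,\infty)$ contains no critical value of $U$, then Krein's function of $U_\hbar$ equals $\hbar^{-d}W(\lambda;U)+O(\hbar^{1-d})$, uniformly on $I$.

\begin{theorem}\label{weyl}
Let $d\geq3$ and let $V\in L^1\cap L^{d/2}$ be real. Then, for every $\lambda>0$,
\[
\lim_{\hbar\to0}\hbar^d\xi(\lambda;V_\hbar)=W(\lambda;V).
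\]
\end{theorem}

\begin{proof}
Fix $0<r<1/4$. Functions $U$ with $U_\pm\in C_c^\infty$ are dense in $L^1\cap L^{d/2}$. For such $U$ and $\theta>0$, consider the $\R^2$-valued functions
\[
F_\pm=\theta(G_V+G_U)\pm\theta^{-1}(G_V-G_U).
\]
With $R=R_0(\lambda+\I0)$ we have
\[
K_V(\lambda)-K_U(\lambda)=\tfrac14\big(F_+RF_+^*-F_-RF_-^*\big).
\]
Up to zero summands, $F_\pm RF_\pm^*$ is unitarily equivalent to $|F_\pm|R|F_\pm|$. Taking first $\theta$ small and then $U$ close to $V$, we can make $F_\pm$ arbitrarily small in $L^2\cap L^d$. By \eqref{sub} and Theorem \ref{resolvent}, applied to $|F_\pm(\hbar\,\cdot)|$, we can therefore choose $U$ such that $\|U-V\|_{L^1\cap L^{d/2}}\leq r$ and
\[
\cN_\pm\big(r;K_{V_\hbar}(\lambda)-K_{U_\hbar}(\lambda)\big)\leq r\hbar^{-d}\qquad\text{for all }\hbar>0.
\]
Put $U^\sigma=U_+/(1-\sigma)-U_-/(1+\sigma)$. By Sard's theorem there is $\sigma\in(2r,3r)$ such that $\lambda$ is not a critical value of $U^{\pm\sigma}$.

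For fixed $\hbar$, the operator $K_{U_\hbar}(\lambda')$ is norm continuous in $\lambda'$, and its imaginary part is continuous in $\fS^1$. By \eqref{crude} we can choose $\lambda'$ with $|\lambda'-\lambda|\leq\hbar$ such that
\[
\cN_\pm\big(r;K_{U_\hbar}(\lambda)-K_{U_\hbar}(\lambda')\big)\leq1
\]
and such that \eqref{xi} agrees with Krein's function at $\lambda'$ for both $U^{\pm\sigma}_\hbar$. In the notation of Lemma \ref{index} we have $\Gamma_\sigma K_U\Gamma_\sigma=K_{U^\sigma}$. That lemma and \eqref{sub} give
\[
\xi(\lambda';U^{-\sigma}_\hbar)-r\hbar^{-d}-1\leq\xi(\lambda;V_\hbar)\leq\xi(\lambda';U^\sigma_\hbar)+r\hbar^{-d}+1 .
\]
By Robert's theorem, all limit points of $\hbar^d\xi(\lambda;V_\hbar)$ lie between $W(\lambda;U^{-\sigma})-r$ and $W(\lambda;U^\sigma)+r$. Since $W(\lambda;\cdot)$ is continuous on $L^1\cap L^{d/2}$, the claim follows as $r\to0$.
\end{proof}

\begin{remark}
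For every attractive potential of finite phase space volume, the two sides of \eqref{CLR} thus have the same order in the semiclassical limit. Theorem \ref{weyl} also shows that, for $d\geq3$, the best constant in \eqref{Born} lies between $1$ and $2$. We do not determine it.
\end{remark}

\appendix
\section{A counting lemma}

The following bound is known. The argument is that of Rumin \cite{Ru} and Frank \cite{Fr}.

\begin{lemma}\label{rumin}
Let $m\geq0$ be locally integrable and tend to zero at infinity. Let $G$ be real and such that $Gm(D)^{1/2}$ is compact. Then
\[
n_+(1;Gm(D)G)\leq(2\pi)^{-d}\iint\big(4G(x)^2m(\eta)-1\big)_+\rd\eta\rd x .
\]
\end{lemma}

\begin{proof}
Let $N$ be the left side, and assume that the right side is finite. There are orthonormal $f_1,\dots,f_N$ such that $u_j=m(D)^{1/2}f_j$ satisfies $\|Gu_j\|_2\geq1$. For $E>0$ let $u_j^E$ be the part of $u_j$ with frequencies in $\{m<1/E\}$. By Plancherel's theorem, $\int_0^\infty\|u_j^E\|_2^2\rd E\leq1$. By Bessel's inequality,
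\[
\sum_j|u_j(x)-u_j^E(x)|^2\leq\beta(E):=(2\pi)^{-d}\int_{m\geq1/E}m\rd\eta .
\]
Hence $\sum_j|u_j^E|^2\geq\frac12\sum_j|u_j|^2-\beta(E)$. Integrating over $0<E<4G(x)^2$ and over $x$, we find
\[
N\geq2N-\int\int_0^{4G(x)^2}\beta(E)\rd E\rd x .
\]
The last integral is the right side of the claim.
\end{proof}

\section{An index lemma}

These properties of \eqref{iota} are standard, compare \cite{GM,PuInv}.

\begin{lemma}\label{index}
The function $\iota$ is nonincreasing. Let $\Gamma_\sigma=(1-\sigma)^{-1/2}\oplus(1+\sigma)^{-1/2}$. For compact selfadjoint $M,M'$ and $0<\sigma<1$,
\[
\iota(\Gamma_{-\sigma}M\Gamma_{-\sigma})-n_+(\sigma;M')\leq\iota(M+M')\leq\iota(\Gamma_\sigma M\Gamma_\sigma)+n_-(\sigma;M').
\]
\end{lemma}

\begin{proof}
Consider operators $X=(a\oplus(-b))+M$ with $a,b>0$ and $M$ compact and selfadjoint. Define $\ind X$ by \eqref{iota}, with $P$ the negative spectral projection of $X$. This is the Fredholm index of $Q:\Ran P\to\Ran Q$, so it is locally constant at invertible $X$.

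Let $\Pi_n\uparrow1$ be finite rank projections commuting with $J$. Then $\Pi_nM\Pi_n\to M$ in norm. So, for invertible $X$ and large $n$, $\ind X$ is the number of negative eigenvalues of $\Pi_nX\Pi_n$ minus $\rank\Pi_nQ$. For general $X$ and small $\epsilon>0$, the operator $X+\epsilon$ is invertible and has the same $P$. From the corresponding facts for matrices we conclude that $\ind$ is nonincreasing, changes by at most $n$ under a perturbation of rank $n$, and is invariant under $X\mapsto\Gamma_{\pm\sigma}X\Gamma_{\pm\sigma}$.

Finally,
\[
J-\sigma+M-F\leq J+M+M'\leq J+\sigma+M+F'
\]
with operators $F$ and $F'$ of ranks $n_-(\sigma;M')$ and $n_+(\sigma;M')$. Since $\Gamma_{\pm\sigma}(J\mp\sigma)\Gamma_{\pm\sigma}=J$, the lemma follows.
\end{proof}

\end{document}
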